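# Classification of extensions of classifiable C\*-algebras without fullness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eilers, Restorff and Ruiz classified full extensions of certain simple C\*-algebras by the six-term exact sequence. We remove the fullness hypothesis. We allow the ideal and the quotient to be arbitrary stably unital classifiable algebras, and we lift every isomorphism of invariants. The invariant consists of K-theory, traces and one secondary pairing, which cannot be omitted in general. In real rank zero the ordered six-term sequence suffices, which answers a question of those authors.

## 1. Introduction

Call a C\*-algebra *classifiable* if it is separable, simple, nuclear, $\mathcal Z$-stable and satisfies the UCT. We study essential extensions
$$0\to B\xrightarrow{\iota}E\xrightarrow{q}A\to0 \tag{1}$$
in which $A$ and $B$ are stably isomorphic to unital classifiable algebras. Each may be finite or purely infinite. The extension is *full* if its Busby map sends nonzero elements to full elements of the corona algebra.

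### Known results

Rørdam [R1] classified the stable extensions (1) when $A$ and $B$ are purely infinite. Eilers, Restorff and Ruiz [ERR1] extended this to full extensions in which $A$ and $B$ have a KK-lifting property. That property holds for Kirchberg algebras and for algebras of tracial rank zero. Later work gives strong and unital classification and allows some non-simple ideals or quotients [ERR3, GR, AL, AEGL]. In these theorems fullness is either assumed or automatic. Without fullness, ordered K-theory is not complete [ERR2]. The concluding section of [ERR1] asks whether all real rank zero extensions of simple classifiable algebras are classified by the six-term sequence in total K-theory.

Some non-full Busby maps have been classified up to unitary equivalence by KK-groups with coefficients in the corona algebra. Gabe, Lin and Ng [GLNg] treat ideals with continuous scale. Ng and Wang [NW1, NW2] treat all strongly $\mathcal O_\infty$-stable Busby maps. This excludes some extensions already when $B$ is AF with infinitely many extremal traces [NW2, 2.9], because corners of the corona algebra can then be finite.

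### The invariant

Let $\tilde T(D)$ be the cone of densely finite lower semicontinuous traces on $D$, with the topology of pointwise convergence on the Pedersen ideal $\operatorname{Ped}(D)$. Let $L(D)$ be the space of continuous linear real functions on $\tilde T(D)$. Write $\hat x(\tau)=\tau(x)$, and let $\rho_D:K_0(D)\to L(D)$ be the usual pairing. Traces are extended to matrices without normalisation.

A *tame lift* of a projection $p\in M_n(A)$ is a positive contraction $k\in M_n(E)$ lifting $p$ with $k-k^2\in\operatorname{Ped}(M_n(B))$. Let $\chi:\mathbb R\to[0,1]$ be $0$ on $(-\infty,\frac13]$, $1$ on $[\frac23,\infty)$, and linear in between. Then $\chi(h)$ is tame for every self-adjoint lift $h$. Every tame lift lies in $\operatorname{Ped}(M_n(E))$, because $k-\chi(k)$ is a multiple of $k-k^2$.

Let $k,k'$ be tame lifts of $p$. The element $y=kk'+(1-k)(1-k')$ lies in $1+M_n(B)$, and $ky\equiv yk'$ modulo $\operatorname{Ped}(M_n(B))$. This ideal is dense in $M_n(B)$, so $y$ is congruent to an invertible element $y_0$. Hence
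$$k-y_0k'y_0^{-1}\in\operatorname{Ped}(M_n(B)). \tag{2}$$
Equivalent projections are stably conjugate by liftable unitaries. We therefore get a homomorphism
$$\vartheta_E:K_0(A)\to L(E)/\iota_*L(B),\qquad [p]\mapsto\hat k .$$
The definition works for any extension with stably unital quotient.

**Definition.** $\operatorname{Inv}(E)$ consists of

- the six-term exact sequence of (1);
- the maps of topological cones $\tilde T(A)\to\tilde T(E)\to\tilde T(B)$;
- the pairings $\rho_A,\rho_E,\rho_B$ and $\vartheta_E$.

An isomorphism of invariants consists of isomorphisms of the six groups and the three cones that respect all these maps.

### New results

**Theorem A.** *Let $E_1,E_2$ be as in (1). Every isomorphism $\operatorname{Inv}(E_1)\to\operatorname{Inv}(E_2)$ is induced by an isomorphism $E_1\otimes\mathcal K\to E_2\otimes\mathcal K$. If the $E_i$ are unital and the class of the unit is preserved, it is induced by an isomorphism $E_1\to E_2$.*

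**Corollary B.**

1. *The pairing $\vartheta$ can be omitted if the stabilised extensions are full, or if the cones $\tilde T(B_i)$ are finite dimensional, or if the exponential maps vanish.*
2. *Suppose $E_1,E_2$ have real rank zero. Then every isomorphism of six-term sequences that is an order isomorphism on the three $K_0$-groups is induced by an isomorphism $E_1\otimes\mathcal K\to E_2\otimes\mathcal K$.*

**Theorem C.** *There are $E_1,E_2$ as in (1) that are not stably isomorphic, although their invariants are isomorphic once $\vartheta$ is omitted.*

Corollary B(2) answers the question of [ERR1] affirmatively, and coefficients are not needed. Elementary subquotients cause no difficulty here: essential extensions with $B=\mathcal K$ are full, and our proof of the stable statement also applies to $A=\mathcal K$. We do not treat stably projectionless or non-simple $A$ and $B$.

Two ingredients may be useful elsewhere. Theorem 4.5 is a uniqueness theorem for Busby maps with no infiniteness assumption. Proposition 5.1 realises KK-classes and rotation maps by automorphisms of any unital classifiable algebra. Earlier versions of the latter assume tracial rank zero or UHF-stability [KK, LN, GLN].

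Section 4 adapts the trace-kernel method of [Sc, CGSTW] to corona algebras. Section 5 builds on Kishimoto and Kumjian [KK]. The algebra in Section 6 refines Rørdam's [R1]. Pedersen ideals are used in a related way in [GM].

## 2. Conventions and quoted results

We write $\Sigma$ for suspension, $T(D)$ for the tracial states, and $d_\tau(x)=\lim_n\tau(x^{1/n})$. For non-separable $D$, the group $KK(A,D)$ is the direct limit over separable subalgebras. The UCT and exactness in the second variable persist [CGSTW, Appendix B].

Fix a positive contraction $z\in\mathcal Z$ whose distribution is Lebesgue measure on $[0,1]$ [R2]. If a C\*-subalgebra $S$ commutes with a unital copy of $\mathcal Z$, then $S\mathcal Z$ spans a copy of $S\otimes\mathcal Z$. Every bounded trace on it is a product trace.

A unital algebra is *$\mathcal Z$-saturated* if every separable subset commutes with a unital copy of $\mathcal Z$. It is then *separably $\mathcal Z$-stable*, meaning that every separable subset lies in a separable $\mathcal Z$-stable subalgebra.

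**(F1)** [FS, Theorems A, B] If $C$ is separable, non-unital and $\mathcal Z$-stable, then $M(C)/C$ is $\mathcal Z$-saturated and every corner of $M(C)$ is separably $\mathcal Z$-stable. In particular, a self-adjoint or unitary element of such a corner is a limit of elements of the same kind that commute with unital copies of $\mathcal Z$.

**(F2)** Let $D$ be unital and separably $\mathcal Z$-stable. Full projections over $D$ with the same $K_0$-class are equivalent [J, Theorem 1]. If $x\in M_m(D)_+$ and $d_\lambda(x)<n$ for all normalised 2-quasitraces $\lambda$, then $x\precsim1_n$ [R2, §§3–4; BH].

**(F3)** Let $A$ be separable and nuclear, and let $C$ be separable, stable and $\mathcal Z$-stable.

- A homomorphism $\theta:A\to M(C)$ is absorbing if and only if its forced unitisation is full [EK; CGSTW, §5].
- If $\theta$ is absorbing, every class in $KK(A,C)$ is represented by a Cuntz pair $(\theta',\theta)$ with $\theta'$ absorbing [CGSTW, Theorem 5.14].
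- If such a pair has class zero, then $u_t\theta'(\cdot)u_t^*\to\theta$ pointwise in norm for a continuous path of unitaries $u_t\in1+C$ [FS, Theorem 5.5; Sz].

**(F4)** [CETW, Theorem A; CCEGSTW, Theorem 1.4] Let $C$ be unital, separable and nuclear. Let $S$ be unital, separable and $\mathcal Z$-stable with $T(S)\ne\emptyset$. Unital homomorphisms $C\to S$ that agree on $T(S)$ are unitarily equivalent in the uniform tracial sequence algebra of $S$.

**(F5)** [GLN, CGSTW, El] For unital classifiable algebras, unital morphisms of the Elliott invariant lift to homomorphisms, and isomorphisms lift to isomorphisms. Every metrisable Choquet simplex and every countable abelian $K_1$-group occur together with $(K_0,[1])=(\mathbb Z,1)$.

## 3. Ideals of the multiplier algebra

Let $B=B_0\otimes\mathcal K$ with $B_0$ unital and classifiable. Put $M=M(B)$ and $Q=M/B$, with quotient map $\pi$. Each $\tau\in\tilde T(B)$ has a canonical lower semicontinuous extension to $M_+$, also written $\tau$. For $x\in M_+$, the function $\hat x$ is lower semicontinuous and affine on $T=T(B_0)$.

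If $B$ is purely infinite, then $Q$ is simple and purely infinite and $K_*(M)=0$. The propositions below are then trivial, with $J=M$. So in the proofs we assume $T\neq\emptyset$ and use two known facts.

**(M1)** The map $P\mapsto\hat P$ is a bijection from equivalence classes of projections in $M\setminus B$ onto the lower semicontinuous affine functions $T\to(0,\infty]$.

This combines the computation of $\operatorname{Cu}(B)$ [ERS], stable rank one [R2], the classification of Hilbert modules [CEI], and Kasparov's stabilisation theorem.

**(M2)** A projection $P$ with $\hat P$ finite and continuous lies in every ideal of $M$ that properly contains $B$ [KNZ].

For $y\in M_+$, choose a projection $P\in M$ with $PB\cong\overline{yB}$, and call it a *support projection* of $y$. The adjointable map $y^{1/2}:B\to\overline{yB}$ gives $v\in M$ with $v^*v=y$ and $(vv^*)^{1/n}\to P$ strictly. Thus $y\precsim P$ and $\hat P(\tau)=d_\tau(y)$.

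**Proposition 3.1.** *Let $P\in M\setminus B$ be a projection and let $J$ be the ideal it generates. Put*
$$R=PMP,\qquad X=\{\tau\in\tilde T(B):\tau(P)<\infty\},\qquad W=L(B)|_X .$$

*(a) Every bounded 2-quasitrace on $R$ is a trace, and $K_0(R)\to\operatorname{Aff}T(R)$ is onto.*

*(b) If a self-adjoint $x\in\operatorname{Ped}(J)$ is annihilated by $X$, it is annihilated by $\tilde T(J)$.*

*(c) Pairing with $X$ identifies $K_0(J)$ with a real vector space $V\supseteq W$ of functions on $X$.*

*(d) $K_1(J)=0$.*

*Proof.* (a) For positive invertible $x\in R$, let $P_x\notin B$ be a projection with $\hat P_x=\hat x$. By (M1), $P_{x+y}\sim P_x\oplus P_y$. In particular $P_x\oplus P_{nP-x}\sim P\otimes1_n$ for $n>\|x\|$, so we may take $P_x\in M_n(R)$.

Let $\lambda$ be a normalised 2-quasitrace on $R$. The map $x\mapsto\lambda(P_x)$ is additive, nonnegative and unitarily invariant. It therefore extends to a tracial state $\lambda'$. We show $\lambda=\lambda'$. By continuity and (F1), it suffices to consider $x$ with spectrum in $(0,1)$ that commutes with a unital copy $\mathcal Z\subset R$.

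Put $y=(x-z)_+$. Every bounded trace $\mu$ on $C^*(x,\mathcal Z)$ is a product, so $d_\mu(y)=\mu(x)$. This applies to each $\tau\in X$, and to $\lambda$ by Haagerup's theorem [H]. Both $x$ and $y\ge(\varepsilon-z)_+$ are full in $R$, where $\varepsilon=\min\operatorname{sp}(x)$. Hence $d_\tau(y)=\infty=\tau(x)$ for $\tau\notin X$.

So $P_x$ is a support projection of $y$, and
$$\lambda(x)=d_\lambda(y)\le\lambda(P_x)=\lambda'(x).$$
The same inequality for $P-x$ gives equality. Finally, every element of $\operatorname{Aff}T(R)$ is represented by a difference of positive invertible elements. The formula $\lambda(x)=\lambda(P_x)$ then gives surjectivity.

(b) Write $x=\sum a_iPb_i$. Replacing $x$ by the real part of $\sum Pb_ia_iP$ changes no trace values, so assume $x\in R$. For $c>\|x\|$, the elements $x+cP$ and $cP$ have the same trace function, both being infinite off $X$. So $P_{x+cP}\sim P_{cP}$, and $\lambda(x)=0$ for all $\lambda\in T(R)$.

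(c) By (M1), $K_0(J)=K_0(R)$ is the Grothendieck group of the cone of those $f$ for which $f+g=n\hat P$ for some $g$ and $n$. Here $f$ and $g$ range over the functions in (M1). This cone is closed under positive scalars and contains all continuous strictly positive affine functions. If $f=f'$ on $X$, then $f+\hat P=f'+\hat P$ everywhere. This proves (c).

(d) We use an Eilenberg swindle. After replacing $P$ by a multiple, it suffices to show $[u]=0$ for a unitary $u\in R$ that commutes with a unital copy $\mathcal Z\subset R$.

For $0<t<\infty$, let $F_t$ be the non-compact countably generated Hilbert $\mathcal Z$-module of rank $t$. By (M1) for $\mathcal Z$,
$$F_s\oplus F_t\cong F_{s+t},\qquad \mathcal Z\oplus F_1\cong F_2,\qquad\bigoplus_{n\ge1}F_{2^{-n}}\cong F_1 .$$
The module $H_t=F_t\otimes_{\mathcal Z}PB$ has rank function $t\hat P$. It is therefore a direct summand of some $(PB)^n$, and unitaries on it define classes in $K_1(R)$.

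Let $u_t=1\otimes u$ on $H_t$. Then $[u]+[u_1]=[u_2]=2[u_1]$, so $[u]=[u_1]$. On $\bigoplus_n H_{2^{-n}}\cong H_1$ put
$$w=\bigoplus_{n\ge1}(u_{2^{-n}})^{2^{n-1}} .$$
Since $u_t\oplus u_t\cong u_{2t}$, we have $w\oplus w\cong u_1\oplus w^2$. Hence $[u_1]=0$. ∎

**Proposition 3.2.** *Let $p\in Q$ be a nonzero projection with tame lift $k$. The preimage $J\subset M$ of the ideal generated by $p$ is generated by a projection $P\notin B$ with $\hat P=\hat k+f$ for some $f\in L(B)$.*

*Proof.* By (2), the choice of tame lift is irrelevant. We may also conjugate $p$ by a liftable unitary. Choose a self-adjoint $h\in M$ that commutes with a unital copy of $\mathcal Z$ and satisfies $\|\pi(h)-p\|<\frac1{10}$. Put $c=h+z/10$. Then $\chi(\pi(c))$ is a projection at distance less than $1$ from $p$. So we may assume $k=\chi(c)$.

Let $g$ be a bounded Borel function supported in $[\frac13,\frac23]$. By the product formula for traces, its integral against the $\tau$-distribution of $c$ is $\tau(g_1(h))$, where
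$$g_1(s)=\int_0^1g(s+r/10)\,dr .$$
The function $g_1$ is continuous, and its support is a compact set disjoint from the spectrum of $\pi(h)$. Thus $g_1(h)\in\operatorname{Ped}(B)$, and the integral is continuous in $\tau$. Take $g=1_{(1/3,2/3)}$ and $g=(1-\chi)1_{(1/3,2/3)}$. We find that $d_\tau(k-k^2)$ is finite and continuous, and that $d_\tau(k)=\tau(k)+f(\tau)$ with $f\in L(B)$.

Let $P$ be a support projection of $k$, with $v$ as above. Then $\hat P=\hat k+f$, $k\precsim P$ and $vv^*\in J$. The closed range of $P-vv^*$ is isomorphic to $\overline{(k-k^2)B}$. By (M2), its support projection lies in $J$. Hence $P-vv^*\in J$, so $P\in J$. ∎

## 4. Maps into corona algebras

Call $D$ *admissible* if it is a nonzero unital corner of the corona of a separable $\mathcal Z$-stable algebra and satisfies
$$x\in M_m(D)_+,\quad d_\lambda(x)<n\ \text{ for all }\lambda\in T(D)\quad\Longrightarrow\quad x\precsim1_n. \tag{3}$$
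Matrix algebras over admissible algebras are admissible. We need two examples.

- The corners $pQp$. By Proposition 3.2, $pQp$ is stably isomorphic to $\pi(R)$. Its quasitraces are therefore traces by Proposition 3.1(a), and (F2) gives (3).
- The algebra $C_\infty=\ell^\infty(C)/c_0(C)$, for $C$ unital, finite and classifiable. Here (3) follows by testing on limit traces and using strict comparison in $C$.

For admissible $D$ put
$$\|x\|_2=\sup_{\lambda\in T(D)}\lambda(x^*x)^{1/2},\qquad D_0=\{x:\|x\|_2=0\},\qquad N=D/D_0 .$$
If $T(D)=\emptyset$, then $D_0=D$.

The first half of the next lemma is the folding technique of [MT, PW].

**Lemma 4.1.** *Let $f_1,f_2,\dots$ be bounded continuous paths $[0,\infty)\to D$. There are a unital C\*-algebra $\mathcal S$ of paths containing them and a unital homomorphism $\Phi:\mathcal S\to D$ such that*

- *$\Phi(f)=\lim_t f(t)$ for every convergent $f\in\mathcal S$;*
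- *$\Phi(f_i)\in D_0$ whenever $\|f_i(t)\|_2\to0$.*

*Proof.* Let $D\subset M(C)/C$, and first let $\mathcal S$ be any separable unital algebra of paths. Lift it into a separable algebra $\tilde{\mathcal S}$ of bounded paths in $M(C)$. Include constant paths lifting the limits of the convergent paths in $\mathcal S$. Choose $t_n\uparrow\infty$ with $\|f(t_{n+1})-f(t_n)\|\to0$ for all $f\in\tilde{\mathcal S}$. Choose a dense sequence $(g_j)$ in $\tilde{\mathcal S}$ that includes a dense set of its constant paths.

Take a quasicentral approximate unit $0=e_0,e_1,\dots$ of $C$ with $e_{n+1}e_n=e_n$ such that $c_n=(e_n-e_{n-1})^{1/2}$ satisfies
$$\|[c_n,g_j(t_m)]\|\le2^{-n},\qquad\|c_ng_j(t_n)\|\le\|\pi(g_j(t_n))\|+2^{-n}\qquad(j<n,\ m\le n+1).$$
Put $\Psi(f)=\pi\big(\sum_nc_nf(t_n)c_n\big)$.

We have $c_nc_m=0$ for $|n-m|>1$. Also $\sum_{|n-m|\le1}c_nx_{nm}c_m\in C$ whenever $\|x_{nm}\|\to0$. Apply this to
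$$x_{nm}=f(t_n)c_nc_mg(t_m)-(fg)(t_n)c_nc_m$$
to see that $\Psi$ is multiplicative. The two estimates also give $\Psi=\pi$ on constant paths and $\|\Psi(f)\|\le2\limsup_t\|\pi(f(t))\|$. So $\Psi$ induces a homomorphism $\Phi$ with the first property.

For the second property, it suffices to treat a positive contraction $f$ with $\|f(t)\|_2\to0$. Fix $n$. For large $t$, (3) gives $(f(t)-\frac1n)_+\otimes1_n\precsim1$. So there is a contraction $y\in M_{1,n}(D)$ with $\|y^*y-f(t)\otimes1_n\|\le\frac2n$.

Patch these using a fine partition of unity whose even-indexed functions have disjoint supports, as do the odd-indexed ones. This gives continuous paths $y_0,y_1$ of row contractions with
$$\|y_0^*y_0+y_1^*y_1-f\otimes1_n\|\le3/n\quad\text{for large }t .$$
Include their entries in $\mathcal S$, for all $n$. For $\lambda\in T(D)$ we get
$$n\lambda(\Phi f)\le3+\lambda\Phi(y_0y_0^*+y_1y_1^*)\le5 .$$
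Hence $\Phi(f)\in D_0$. ∎

In particular, asymptotically unitarily equivalent homomorphisms from a separable algebra into $D$ are unitarily equivalent.

**Lemma 4.2.** *Unital homomorphisms $\phi,\psi$ from a separable nuclear algebra to $N$ that agree on traces are unitarily equivalent. The unitary group of $N$ is connected, $K_1(N)=0$, and traces separate $K_0(N)$.*

*Proof.* Assume $N\ne0$. Each $\phi(a)-\psi(a)$ lies in the closed span of commutators. So $\phi$ and $\psi$ agree on all traces of some separable unital $\mathcal Z$-stable subalgebra containing their ranges. Let $a_j,b_j\in D$ lift the values of $\phi,\psi$ on a dense sequence. By (F4) there are contractions $x_n\in D$ such that
$$x_n^*x_n-1,\qquad x_nx_n^*-1,\qquad x_na_j-b_jx_n$$
tend to $0$ in $\|\cdot\|_2$.

Choose a unital $\mathcal Z\subset D$ commuting with all these elements. On $[n,n+1]$ choose a continuous path of positive contractions $g_t\in C^*(1,z)$ from $0$ to $1$ with $\|g_t-g_t^2\|_2\le\frac1{n+1}$. The path
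$$x(t)=(1-g_t)x_n+g_tx_{n+1}$$
satisfies the same three asymptotic relations. Lemma 4.1 turns it into a unitary in $N$ that conjugates $\phi$ to $\psi$.

Let $u\in N$ be unitary, and let $w=e^{2\pi iz}$ in a copy of $\mathcal Z$ commuting with $u$. Both $uw$ and $w$ are Haar unitaries for every trace, so they are conjugate. Hence $u$ is connected to $1$. Applying this to matrix algebras gives $K_1(N)=0$. The last assertion is the first one for maps $\mathbb C^2\to M_n(N)$. ∎

The ideal $D_0$ can have unital quotients, so it need not be separably stable. The next lemma is our substitute.

**Lemma 4.3.** *Every separable subset of $D$ lies in a separable unital subalgebra $S$ such that $S_0\otimes\overline{z\mathcal Zz}$ is stable, where $S_0=S\cap D_0$.*

*Proof.* By (3), $x\otimes1_n\precsim1$ for all $x\in(D_0)_+$ and all $n$. By countably many enlargements, choose $S$ so that this holds within $S$ for all $x\in(S_0)_+$.

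By [HR], it suffices to show that a dense set of positive elements $a$ are each Cuntz below an element orthogonal to $a$. We may take $a$ in the hereditary subalgebra generated by $e\otimes(z-\varepsilon)_+$, where $e=(e_0-\varepsilon)_+$ and $e_0\in(S_0)_+$.

Let $g\neq0$ be a positive function of $z$ supported in $(0,\varepsilon)$. By simplicity, $(z-\varepsilon)_+\precsim g\otimes1_n$ for some $n$. Choose $y\in M_{1,n}(S)$ with $y^*y=e\otimes1_n$. Then $yy^*\in S_0$ and $a\precsim yy^*\otimes g\perp a$. ∎

Suppose a unitary $w$ commutes with a unital homomorphism $\phi:A\to D$. Together they define a homomorphism on $A\otimes C(\mathbb T)$. Let $\operatorname{Bott}(\phi,w)\in KK(\Sigma A,D)$ be the class of its restriction to $\Sigma A$.

**Proposition 4.4.** *Let $A$ be unital, simple, separable and nuclear, and let $\phi:A\to D$ be unital.*

*(a) Suppose $\psi:A\to D$ is unital, $\psi\equiv\phi$ modulo $D_0$, and $[\phi,\psi]=0$ in $KK(A,D_0)$. Then $\phi$ and $\psi$ are unitarily equivalent.*

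*(b) Every class in the image of $KK(\Sigma A,D_0)\to KK(\Sigma A,D)$ equals $\operatorname{Bott}(\phi,w)$ for some $w$.*

*Proof.* In each part we take $S$ as in Lemma 4.3, large enough to contain the given data. We may assume $S_0\ne0$. Choose a unital $\mathcal Z\subset D\cap S'$, and put $\Lambda=S_0\otimes\mathcal Z\subset D_0$. The Hilbert $\Lambda$-module $H=\overline{z\Lambda}$ is full, and its algebra of compact operators is stable. Hence $H\cong\ell^2(\Lambda)$ [Br, Theorem 4.23]. The algebra $S$ acts unitally on $\Lambda$ and on $H$ by left multiplication.

(a) Arrange that $[\phi,\psi]=0$ in $KK(A,S_0)$. On $\Lambda\oplus H\oplus H$, the maps $\phi\oplus\phi\oplus0$ and $\psi\oplus\phi\oplus0$ form a Cuntz pair of class zero. Their unitisations are full because $A$ is simple. By (F3), they are asymptotically conjugate by unitaries $u_t$ with $u_t-1$ compact.

The compact operators on this module form the hereditary subalgebra of $M_3(\Lambda)$ generated by $1\oplus z\oplus z$. The differences
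$$u_t(\phi\oplus\phi\oplus0)(a)u_t^*-(\psi\oplus\phi\oplus0)(a)$$
lie in that subalgebra, so they tend to $0$ in $M_3(D)$ as well. By Lemma 4.1, the two maps are unitarily equivalent in $M_3(D)$. The same holds with $\phi$ and $\psi$ interchanged.

Now use Connes' $2\times2$ matrix trick. The relative commutant $M_2(D)\cap(\phi\oplus\psi)(A)'$ is $\mathcal Z$-saturated. We have shown that its diagonal projections satisfy
$$e_1\oplus e_1\sim e_1\oplus e_2\sim e_2\oplus e_2 .$$
So $e_1$ and $e_2$ are full and have the same $K_0$-class. By (F2), $e_1\sim e_2$, which is the assertion.

(b) Let $\Psi:A\otimes C(\mathbb T)\to D$ be given by $\phi$ and $e^{2\pi iz}$, using a first copy of $\mathcal Z$ that commutes with $\phi(A)$. Put this copy inside $S$. Then $\Psi$ is full in $S$, and $\Psi|_{\Sigma A}$ is null-homotopic. Arrange that the given class comes from $KK(\Sigma A,S_0)$. Extend it to $\kappa\in KK(A\otimes C(\mathbb T),\Lambda)$ vanishing on $A\otimes1$.

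Let $\theta$ be the action of $\Psi\oplus0$ on $H\oplus H$. By (F3) there is an absorbing $\theta'$ with $[\theta',\theta]=\kappa$. Then
$$\Psi'=(\Psi\oplus0)+(\theta'-\theta)$$
is a homomorphism into $M_2(D)$, and its restriction to $\Sigma A$ has the required class.

The restrictions $\theta'|_A$ and $\theta|_A$ are absorbing and have difference class zero. As in (a), $\Psi'|_A$ is unitarily equivalent to $\phi\oplus0$. Conjugate so that they are equal. Then $\Psi'$ takes values in $D$, and we let $w$ be the image of the generator of $C(\mathbb T)$. ∎

We return to $B$, $M$ and $Q$ from Section 3.

**Theorem 4.5.** *Let $A$ be unital, simple, separable and nuclear, and satisfy the UCT. Let $\phi:A\to Q$ be a nonzero homomorphism generating the ideal $I=J/B$, and put $p=\phi(1)$.*

*(a) Suppose $\psi:A\to Q$ also generates $I$, that $[\psi]=[\phi]$ in $KK(A,I)$, and that $\lambda\psi=\lambda\phi$ for all $\lambda\in\tilde T(I)$. Then $\psi=v\phi(\cdot)v^*$ for some $v\in Q$ with $v^*v=p$.*

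*(b) Suppose $b\in KK(A,B)$ vanishes in $KK(A,J)$. Then $b=\partial\operatorname{Bott}(\phi,w)$ for a unitary $w\in pQp\cap\phi(A)'$, where $\partial:KK(\Sigma A,I)\to KK(A,B)$ is the boundary map.*

*Proof.* Let $D=pQp$, a full corner of $I$. Let $I_0\subset I$ be the ideal corresponding to $D_0$. By Propositions 3.2 and 3.1(a), the composite
$$K_0(J)\to K_0(I/I_0)=K_0(N)\to\operatorname{Aff}T(D)$$
is onto. The second arrow is injective by Lemma 4.2. So $K_0(J)\to K_0(I/I_0)$ is a surjection of rational vector spaces, and it splits. Both $K_1$-groups vanish. By the UCT,
$$KK(\Sigma A,J)\to KK(\Sigma A,I/I_0)\quad\text{is onto.} \tag{4}$$
This map factors through $KK(\Sigma A,I)$. By exactness, $KK(A,I_0)\to KK(A,I)$ is injective.

(a) Apply (F2) in the corner of $M_2(I)$ cut by $p\oplus\psi(1)$. It shows that $p\sim\psi(1)$, so we may assume $\psi(1)=p$. By Lemma 4.2, we may assume $\psi\equiv\phi$ modulo $D_0$. The injectivity just proved gives $[\phi,\psi]=0$ in $KK(A,D_0)$. Apply Proposition 4.4(a).

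(b) By exactness, $b=\partial\kappa$ for some $\kappa\in KK(\Sigma A,I)$. By (4), we can change $\kappa$ by a class from $KK(\Sigma A,J)$ so that it vanishes in $KK(\Sigma A,I/I_0)$. This does not change $\partial\kappa$. Now $\kappa$ comes from $I_0$, and Proposition 4.4(b) applies. ∎

## 5. Automorphisms with prescribed mapping torus

Groups are now $\mathbb Z/2$-graded, and spaces of affine functions sit in degree $0$. Fix a homomorphism $\rho:K\to V$ into a real vector space. A *marked extension* of $H$ by $K$ is an exact sequence $0\to K\to G\to H\to0$ together with a homomorphism $r:G\to V$ extending $\rho$.

Isomorphism classes of marked extensions form a group under Baer sum, with markings added. A marked extension is zero exactly when it has a splitting $s$ with $rs=0$. These are the order extensions of [KK].

Let $C$ be unital and classifiable. Let $\operatorname{Aut}_0(C)$ be the group of automorphisms acting trivially on K-theory and traces. For $\beta\in\operatorname{Aut}_0(C)$, the mapping torus
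$$\mathsf T_\beta=\{f\in C([0,1],C):f(1)=\beta(f(0))\}$$
gives an extension
$$\omega(\beta):\quad0\to K_*(C)\to K_{*+1}(\mathsf T_\beta)\to K_{*+1}(C)\to0 .$$
It is marked by the rotation map $r_\beta:K_1(\mathsf T_\beta)\to L(C)$, where
$$r_\beta[u](\tau)=\frac1{2\pi i}\int_0^1\tau(u'u^*)\,dt .$$
The rotation map is defined, and is natural, for any automorphism of a C\*-algebra with an invariant densely finite lower semicontinuous trace [Co].

Concatenation of paths shows that $\omega$ is a homomorphism. Under the UCT, the underlying extension of $\omega(\beta)$ is $KK(\beta)-1$, up to a fixed sign in each degree.

**Proposition 5.1.** *Every marked extension $(G,r)$ of $K_{*+1}(C)$ by $(K_*(C),\rho_C)$ is $\omega(\beta)$ for some $\beta\in\operatorname{Aut}_0(C)$. In particular, every class in $KK(C,C)$ that induces the identity on K-theory comes from $\operatorname{Aut}_0(C)$.*

*Proof.* If $C$ is purely infinite, this is the Kirchberg–Phillips theorem [Ph]. Assume $C$ is finite, and put $\Omega=L(C)/\overline{\rho_CK_0(C)}$, a divisible group.

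**Step 1: reduction to the case where $G$ is pure and $r(G)\subset\overline{\rho_CK_0(C)}$.**

We recall the total invariant of [CGSTW, §3]. There is an exact sequence
$$0\to\Omega\to\overline K{}_1^{\rm alg}(C)\xrightarrow{a}K_1(C)\to0 .$$
There are also natural maps $\zeta_n:K_0(C;\mathbb Z/n)\to\overline K{}_1^{\rm alg}(C)$. They are compatible with the coefficient maps induced by $\mathbb Z/n\subset\mathbb Z/nm$, and $a\zeta_n$ is the Bockstein map $\nu_n$.

Let $\kappa$ be an automorphism of total K-theory that fixes $K_*(C)$. Let $t:K_1(C)\to\Omega$ satisfy $\zeta_n(\kappa-1)=t\nu_n$ for all $n$. By [CGSTW, Corollary 9.10], some $\beta\in\operatorname{Aut}_0(C)$ induces $\kappa$ and acts as $1+ta$ on $\overline K{}_1^{\rm alg}(C)$.

Such a $t$ exists for every $\kappa$. Indeed, $\zeta_n(\kappa-1)$ takes values in $\Omega$ and vanishes on $\ker\nu_n$. These maps define a homomorphism on the torsion subgroup of $K_1(C)$, and it extends by divisibility. KK-classes with the same action on total K-theory differ by a pure extension. So after subtracting some $\omega(\beta)$, we may assume that $G$ is pure.

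Now $r$ induces a map $t:K_1(C)\to\Omega$, which vanishes on torsion by purity. Realise $\kappa=1$ and this $t$ by an automorphism $\beta$. Then $\omega(\beta)$ is pure. Its marking also induces $t$, because $r_\beta$ computes the determinant of $\beta(u)u^*$. Subtract $\omega(\beta)$ to complete the reduction.

**Step 2: local splittings.**

Fix projections and unitaries $x_1,x_2,\dots$ over $C$ that generate $K_*(C)$. Let $H_k$ be generated by the first $k$ classes. By purity there are splittings $s_k:H_k\to G$. Adjust them by elements of $K_0(C)$ on a basis of a free complement of the torsion. We can then arrange that $rs_k(x)\to0$ for every $x$.

Choose increasing compact sets $F_k\subset C$ with dense union. Require $F_k$ to contain the entries of $x_1,\dots,x_k$ and of homotopies witnessing a finite generating set of the relations among their classes. Choose $\varepsilon_k>0$ with $\varepsilon_{k+1}\le\varepsilon_k/2$, small enough for the following construction.

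Suppose $w\in C$ is unitary and $\|\beta(c)-wcw^*\|\le2\varepsilon_k$ for $c\in F_k$. Conjugate $x_j$ along a norm-continuous path from $1$ to $w\otimes1$ in the unitary group of $M(C\otimes\mathcal K)$. Then follow the short path to $\beta(x_j)$. This gives a class in $K_*(\mathsf T_\beta)$. It does not depend on the chosen path, since conjugation by multiplier unitaries is trivial on K-theory.

Applying the same construction to the chosen homotopies shows that we obtain a splitting $\sigma_{\beta,w}:H_k\to K_*(\mathsf T_\beta)$. Only the short path contributes to its rotation number. Put $\operatorname{bott}(u)=\sigma_{{\rm id},u}-\sigma_{{\rm id},1}$. Concatenating paths gives
$$\sigma_{\beta,wu}-\sigma_{\beta,w}=\operatorname{bott}(u) \tag{5}$$
on $H_k$, whenever these maps are defined.

*Claim. For each $k$ and each compact $F\supset F_k$ there is $m\ge k$ with the following property. For all $m',m''\ge m$, some unitary $u\in C$ commutes with $F$ up to $\varepsilon_k$ and has $\operatorname{bott}(u)=s_{m''}-s_{m'}$ on $H_k$.*

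Suppose not. Take failing pairs $m_n',m_n''\ge n$, and put $h_n=(s_{m_n''}-s_{m_n'})|_{H_n}$. These maps define
$$h:K_*(C)\to\prod K_{*+1}(C)\Big/\bigoplus K_{*+1}(C).$$
Let $D=C_\infty$. Here $N$ is the uniform tracial sequence algebra, so $K_1(N)=0$ and $K_0(N)=\operatorname{Aff}T(N)$ [CGSTW, Proposition 6.7]. We lift $h$ to $K_{*+1}(D_0)$, one degree at a time.

For $x\in K_1(C)$ we have $\rho_Ch_n(x)\to0$. For large $n$, $h_n(x)+[1]$ is therefore the class of a projection $e_n\in M_2(C)$, unique up to equivalence. The map $x\mapsto y=[(e_n)]-[1]\in K_0(D)$ is a homomorphism. Since $-[1]\le jy\le[1]$ for all integers $j$, every trace kills $y$. So $y$ lies in the subgroup $K_0(D_0)$.

For the other degree, use (F5) to choose monotracial unital classifiable algebras $C_1\subset C_2\subset\cdots$ with
$$K_0(C_n)=\mathbb Z[1],\qquad K_1(C_n)=H_n\cap K_0(C),$$
where the inclusions induce the inclusions of these groups. Choose unital maps $C_n\to C$ inducing $h_n$ on $K_1$. They define a homomorphism $\overline{\bigcup C_n}\to D$, which gives a lift $K_0(C)\to K_1(D)$. The surjection $K_1(D_0)\to K_1(D)$ has divisible kernel, so it splits. This completes the lift.

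By the UCT and Proposition 4.4(b), there is a unitary $(u_n)\in C_\infty\cap C'$ whose Bott class induces this lift, with any prescribed sign in each degree. For a commuting unitary, $\operatorname{bott}$ is the product with the generator of $K_1(C(\mathbb T))$, up to such signs. So $\operatorname{bott}(u_n)=h_n$ on $H_k$ for large $n$. This contradiction proves the claim.

**Step 3: two infinite products.**

We choose $m_1<m_2<\cdots$ and unitaries $u_k$ with
$$\operatorname{bott}(u_k)=g_k:=(s_{m_{k+1}}-s_{m_k})|_{H_k}.$$
Separating even and odd indices avoids a circularity in these choices. Let $w_k=\cdots u_{k-4}u_{k-2}$ be the product of the earlier $u_j$ with $j\equiv k\pmod 2$.

Suppose $m_1,\dots,m_{k-1}$ and $u_1,\dots,u_{k-2}$ have been chosen, so that $w_k$ is known. Choose $m_k>m_{k-1}$ by the claim for $k$ and $F_k\cup w_k^*F_kw_k$. Then choose $u_{k-1}$ by the claim of the previous stage.

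Along even $k$, both $\operatorname{Ad}w_k$ and $\operatorname{Ad}w_k^*$ converge pointwise. So $\beta_0=\lim\operatorname{Ad}w_{2k}$ lies in $\operatorname{Aut}_0(C)$. Put $\sigma_k=\sigma_{\beta_0,w_k}$ for even $k$, and $\sigma_k=\sigma_{k+1}|_{H_k}$ for odd $k$. Then $r_{\beta_0}\sigma_k\to0$ pointwise. By (5), $\sigma_{k+1}-\sigma_k$ equals $g_k$ for even $k$ and $0$ for odd $k$. Define $\beta_1$ in the same way from the odd indices.

The Baer sum $\omega(\beta_0)+\omega(\beta_1)$ thus has local splittings $\sigma_k'$ whose successive differences are $g_k$ and whose markings tend to zero. The splittings $s_{m_k}|_{H_k}$ of $G$ have the same two properties. Hence
$$\sigma_k'(x)+y\mapsto s_{m_k}(x)+y\qquad(x\in H_k,\ y\in K_*(C))$$
is a well-defined isomorphism of extensions. The difference of the markings of $\sigma_k'(x)$ and $s_{m_k}(x)$ is independent of $k$ and tends to zero. So the isomorphism preserves markings. ∎

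## 6. Proof of Theorem A

Use (F5) and Brown's stable isomorphism theorem to lift the given isomorphisms on the ideals and on the quotients. Then pass to full hereditary subalgebras. We may thus assume:

- $B=B_0\otimes\mathcal K$, and $A$ is unital;
- $E_i=E(\phi_i):=\pi^{-1}(\phi_i(A))$ for injective homomorphisms $\phi_i:A\to Q$;
- the isomorphism of invariants is the identity on the K-theory and traces of $A$ and $B$.

Write $\eta:K_*(E_1)\to K_*(E_2)$ and $\gamma:\tilde T(E_2)\to\tilde T(E_1)$ for the remaining maps. Let $\delta:K_*(A)\to K_{*+1}(B)$ be the common boundary map.

Suppose $\psi=v\phi(\cdot)v^*$ with $v^*v=\phi(1)$. The unitary
$$\begin{pmatrix}v&1-vv^*\\1-v^*v&v^*\end{pmatrix} \tag{6}$$
is a product of two symmetries, so it lifts to a unitary $U\in M_2(M)$. Then $\operatorname{Ad}U$ maps $E(\phi\oplus0)$ onto $E(\psi\oplus0)$. Since $E(\phi)$ is a full corner of $E(\phi\oplus0)$ and $M_2(B)\cong B$, we replace $\phi$ by $\phi\oplus0$ whenever convenient.

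### Step 1. The two maps generate the same ideal

Let $k_i$ be a tame lift of $\phi_i(1)$, and put $X_i=\{\tau\in\tilde T(B):\tau(k_i)<\infty\}$. A trace on $E_i$ dominates the canonical extension of its restriction to $B$. So every element of $\tilde T(E_i)$ has the unique form
$$\tau+\mu\circ q,\qquad\tau\in X_i,\ \mu\in\tilde T(A). \tag{7}$$
Thus $X_i$ is the range of the restriction map, and $\tau$ is the least element of its fibre. It follows that $X_1=X_2=:X$, and that $\gamma$ is the identity in the coordinates (7).

Since $\vartheta$ is preserved, $\hat k_1=\hat k_2+f$ on $X$ for some $f\in L(B)$. The equality also holds off $X$, where both sides are infinite. Let $P_i$ be given by Proposition 3.2. Then $\hat P_1+f_1=\hat P_2+f_2$ for suitable strictly positive $f_i\in L(B)$. By (M1) and (M2), $P_1$ and $P_2$ generate the same ideal $J$.

Put $I=J/B$, and let $W\subset V=K_*(J)$ be as in Proposition 3.1.

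### Step 2. The two maps agree on $\tilde T(I)$

First, every $f\in L(E_2)$ equals $\hat x$ for a self-adjoint $x\in\operatorname{Ped}(E_2)$. Indeed, $\overline{k_2E_2k_2}$ is full and is contained in $\operatorname{Ped}(E_2)$. So $\tilde T(E_2)$ is its cone of bounded traces, with the weak\* topology. Then $f$ is a continuous affine function on the tracial states of the forced unitisation, and it vanishes at the canonical character. Such a function is represented by a self-adjoint element with zero scalar part.

Let $a\in A$ be self-adjoint, with self-adjoint lift $x_1\in\operatorname{Ped}(E_1)$. Choose a self-adjoint $x_2\in\operatorname{Ped}(E_2)$ with $\hat x_2=\hat x_1\circ\gamma$. Then $X$ annihilates $x_1-x_2$, and $\tilde T(A)$ annihilates $a-q(x_2)$. By Proposition 3.1(b), for $\lambda\in\tilde T(I)$,
$$\lambda\phi_1(a)=\lambda\pi(x_1)=\lambda\pi(x_2)=\lambda\phi_2(q(x_2))=\lambda\phi_2(a).$$

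### Step 3. The obstruction

Consider maps $\psi_1,\dots,\psi_n:A\to I$ with boundary map $\delta$. Let $E(\psi_1,\dots,\psi_n)\subset M_n(J)$ be the preimage of $\psi_1(A)\oplus\dots\oplus\psi_n(A)$. Put $\bar K=K_*(B)/\operatorname{im}\delta$. There is an exact sequence
$$0\to\bar K\to K_*(E(\psi_1,\dots,\psi_n))\to\Big\{(x_j)\in K_*(A)^n:\sum\delta x_j=0\Big\}\to0 .$$
Write $i_j$ for the injective maps on K-theory induced by the corners $E(\psi_j)$. Write $r$ for the maps to $V$ induced by inclusion in $M_n(J)$.

Let $\Gamma(\phi,\psi)\subset K_*(E(\phi,\psi))$ be the preimage of $\{(x,-x)\}$. It is a marked extension of $K_*(A)$ by $\bar K$.

Call $\xi:K_*(E(\phi))\to K_*(E(\psi))$ a *congruence* if it is compatible with the identities of $K_*(A)$ and $K_*(B)$ and satisfies $r\xi=r$. By Proposition 3.1(c), $\eta$ is a congruence. A congruence gives a splitting of $\Gamma(\phi,\psi)$ over $\ker\delta$:
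$$s_\xi(q_*g)=i_1g-i_2\xi g,\qquad rs_\xi=0 .$$
Define
$$\Delta(\phi,\psi,\xi)=\Gamma(\phi,\psi)/s_\xi(\ker\delta).$$
This is a marked extension of $\operatorname{im}\delta$ by $\bar K$. It vanishes exactly when $s_\xi$ extends to a splitting $s$ on all of $K_*(A)$ with $rs=0$. Addition inside $K_*(E(\psi_1,\psi_2,\psi_3))$ gives
$$\Delta(\psi_1,\psi_3,\xi'\xi)=\Delta(\psi_1,\psi_2,\xi)+\Delta(\psi_2,\psi_3,\xi'). \tag{8}$$

The group $K_0(J)$ is generated by projections over $J$, and each is a tame lift of its image. Hence
$$\vartheta_J(\pi_*y)|_X=y+W\qquad(y\in V). \tag{9}$$
Suppose $g\in\Gamma(\phi_1,\phi_2)$ lies over $x\in K_0(A)$. Then $\pi_*r(g)=\phi_{1*}x-\phi_{2*}x$. By (9),
$$r(g)+W=\vartheta_{E_1}(x)|_X-\vartheta_{E_2}(x)|_X=0 .$$
So the marking of $\Delta(\phi_1,\phi_2,\eta)$ takes values in $W$.

### Step 4. Removing the obstruction

Let $\beta\in\operatorname{Aut}_0(B_0)$, extended to $B$, $M$ and $Q$. It preserves trace functions. So it preserves $J$, and by Proposition 3.1(b,c) it acts trivially on $\tilde T(J)$ and on $V$. For $\phi=\phi_1$, it therefore gives a congruence $\beta_*$ from $E(\phi)$ to $E(\beta\phi)$.

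*Claim. Up to a fixed sign in each degree, $\Delta(\phi,\beta\phi,\beta_*)$ is obtained from $\omega(\beta)$ by restricting to $\operatorname{im}\delta$, pushing out to $\bar K$, and restricting the functions in the marking to $X$.*

Let $Y$ be the algebra of continuous functions $f:[0,3]\to J$ with
$$f(0)=0,\quad f([0,1])\subset E(\phi),\quad f([1,2])\subset B,\quad f(3-t)=\beta(f(t))\ \ (0\le t\le1).$$
It contains the ideal $\Sigma B=C_0((1,2),B)$. The quotient is
$$\bar Y=\{f\in C_0((0,1],E(\phi)):f(1)\in B\}.$$
The map $\bar Y\to\Sigma A$ has contractible kernel, so it is a KK-equivalence. Under this equivalence, evaluation at $1$ induces $\pm\delta$.

Restriction to $[1,2]$ maps $Y$ onto the mapping torus of $\beta$ on $B$, with kernel $\Sigma E(\phi)$. This exhibits $K_{*+1}(Y)$ as the pullback of $\omega(\beta)$ along $\pm\delta$.

Choose a path $e(t)$ of rank-one projections in $M_2$ that equals $e_{11}$ on $[0,1]$ and $e_{22}$ on $[2,3]$. Define
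$$j:Y\to\Sigma E(\phi,\beta\phi),\qquad j(f)(t)=f(t)\otimes e(t).$$
The second copy of $\Sigma A$ is traversed backwards. So $j_*$ maps $K_{*+1}(Y)$ into $\Gamma(\phi,\beta\phi)$. It induces the identity on $K_*(A)$ and the quotient map $K_*(B)\to\bar K$. It sends $g\in K_*(E(\phi))=K_{*+1}(\Sigma E(\phi))$ to $i_1g-i_2\beta_*g$. This proves the claim for the underlying extensions.

It remains to compare markings. The map $rj_*$ is induced by the inclusion $Y\subset\Sigma J$. Restriction to $[s,3-s]$, for $0\le s\le1$, is a homotopy of maps from $Y$ to the mapping torus of $\beta$ on $J$. It runs from that inclusion to restriction to $[1,2]$. Taking rotation numbers for $\tau\in X$ identifies the markings. The claim is proved.

Now consider $\Delta=\Delta(\phi_1,\phi_2,\eta)$. Since $\operatorname{Ext}^2_{\mathbb Z}=0$, its underlying extension is obtained by restriction and pushout from an extension
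$$0\to K_*(B)\to G\to K_{*+1}(B)\to0 .$$
The marking of $\Delta$ gives a $W$-valued homomorphism on the preimage of $\operatorname{im}\delta$ in $G$. Extend it to $G$ by divisibility. Write $L(B)\cong W\oplus W'$, where $W'$ is the kernel of restriction to $X$. Extend the $W'$-component of $\rho_B$ to $G$ as well. This makes $G$ a marked extension with values in $L(B)=L(B_0)$.

By Proposition 5.1 and the claim, there is $\beta$ with $\Delta(\phi_1,\beta\phi_1,\beta_*)=\Delta$. Replace $\phi_1$ by $\beta\phi_1$ and $\eta$ by $\eta\beta_*^{-1}$. Steps 1 and 2 remain valid, and (8) gives $\Delta(\phi_1,\phi_2,\eta)=0$.

### Step 5. Making the Busby maps equal

Extend $s_\eta$ to a splitting $s:K_*(A)\to\Gamma(\phi_1,\phi_2)$ with $rs=0$. By the UCT, $s$ is induced by some $\sigma\in KK(A,E(\phi_1,\phi_2))$. The image of $\sigma$ in $KK(A,A\oplus A)$ has the form $(c_1,-c_2)$, where each $c_i$ induces the identity on K-theory. In particular, each $c_i$ is invertible.

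By Proposition 5.1, there is $\alpha\in\operatorname{Aut}_0(A)$ with $KK(\alpha)=c_2\circ c_1^{-1}$. Replace $\sigma$ by $\sigma\circ c_1^{-1}$ and $\phi_2$ by $\phi_2\alpha$. This changes neither the algebras nor their invariants. Now $\sigma$ lies over $(1,-1)$.

By Proposition 3.1(c,d), $KK(A,J)=\operatorname{Hom}(K_0(A),V)$. The image of $\sigma$ in this group is $rs=0$. Passing to $I$ gives $[\phi_1]=[\phi_2]$ in $KK(A,I)$.

By Step 2, Theorem 4.5(a) applies. After conjugating by a lift of (6), we may assume $\phi_1=\phi_2=\phi$. In particular, $E_1$ and $E_2$ are stably isomorphic.

### Step 6. Realising $\eta$

Form $Y$ with $\beta=\mathrm{id}$. Extending functions by constants on $[1,2]$ splits $Y\to\bar Y$. Composing this splitting with $j$ gives a class $\sigma_0\in KK(A,E(\phi,\phi))$ over $(1,-1)$. By the computation in Step 4, $r\sigma_{0*}=0$, and $\sigma_{0*}=s_{\rm id}$ on $\ker\delta$.

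By exactness, $\sigma-\sigma_0$ comes from some $b\in KK(A,B)$. The map $b_*$ vanishes after composing with $K_*(B)\to V$. For $g\in K_*(E(\phi))$,
$$i_2\iota_*b_*q_*g=(s_\eta-s_{\rm id})(q_*g)=i_2(g-\eta g).$$
Hence $\eta=1-\iota_*b_*q_*$.

Let $b'\in KK(A,B)$ be any class that vanishes in $KK(A,J)$. Choose $w$ for $b'$ by Theorem 4.5(b), and let $U$ lift (6) with $v=w$. Then $\operatorname{Ad}U$ is an automorphism of $E(\phi\oplus0)$. It induces the identity on $A$ and on the K-theory and traces of $B$.

Let $e$ be a projection over the unitisation of this algebra. Up to a fixed sign, $[UeU^*]-[e]$ is the image under $\iota_*$ of the Fredholm index of $eUe$. This index is $\partial[\pi(Ue+1-e)]$, and it vanishes for scalar $e$. The class $[\pi(Ue+1-e)]$ is the image of the product of $[q(e)]$ with the generator of $K_1(C(\mathbb T))$. Therefore
$$(\operatorname{Ad}U)_*=1\pm\iota_*b'_*q_*$$
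on $K_0$. Tensoring with $C(\mathbb T)$ gives the same formula on $K_1$.

By the UCT we can choose $b'$ with $b'_*=\pm b_*$, with any sign in each degree. Such a $b'$ vanishes in $KK(A,J)=\operatorname{Hom}(K_0(A),V)$. For the right choice of signs, $\operatorname{Ad}U$ induces $\eta$.

The composite of all our isomorphisms induces the prescribed maps on K-theory and on the traces of $A$ and $B$. By (7), it also induces $\gamma$. This proves the stable statement.

In the unital case, let $\Theta:E_1\otimes\mathcal K\to E_2\otimes\mathcal K$ be the isomorphism just constructed. The algebra $E_2$ is $\mathcal Z$-stable, being an extension of $\mathcal Z$-stable algebras. The full projections $\Theta(1\otimes e_{11})$ and $1\otimes e_{11}$ have the same $K_0$-class, so they are equivalent by (F2). Conjugating by the partial isometry gives the required isomorphism $E_1\to E_2$. ∎

## 7. The role of $\vartheta$

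**Proof of Corollary B.** (1) The restriction of $\vartheta_E$ to $\tilde T(A)$ is $\rho_A$.

If the stabilised extension is full, then $X=\{0\}$. If $\tilde T(B)$ is finite dimensional, then every linear function on $X$ extends to an element of $L(B)$. In both cases (7) shows that $\iota_*L(B)$ is the kernel of $L(E)\to L(A)$. So $\rho_A$ determines $\vartheta_E$.

In general, (7) and (9) give $\vartheta_E(q_*g)=\rho_E(g)+\iota_*L(B)$ for $g\in K_0(E)$. This determines $\vartheta_E$ when the exponential map vanishes.

(2) In real rank zero, projections lift. So the exponential map vanishes, and $B$, $E$ and $A$ are all stably isomorphic to unital nuclear algebras of real rank zero. For such an algebra, the pairing identifies $\tilde T$ with the cone of positive homomorphisms $K_0\to\mathbb R$, with the pointwise topology [BH, H]. Hence the ordered six-term sequence determines $\operatorname{Inv}(E)$ naturally. Apply Theorem A. ∎

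**Proof of Theorem C.** Let $B_0$ be unital and classifiable with $(K_0,[1])=(\mathbb Z,1)$ and $K_1=\mathbb Z$, and with $T$ the simplex of probability measures on $\mathbb N\cup\{\infty\}$. By (M1), choose projections $P_1,P_2\in M$ whose trace functions on the extreme boundary are
$$f_1(n)=n^2,\qquad f_2(n)=n^2+n\quad(n\ge1),\qquad f_i(\infty)=\infty .$$

Let $J_c$ be the ideal generated by a projection outside $B$ with continuous trace function. Every projection over $J_c$ has continuous trace function, because two lower semicontinuous functions with continuous sum are continuous. Since $K_1(J_c)=0$, some projection $p$ over $J_c/B$ has nonzero exponential class in $K_1(B)=\mathbb Z$. By Proposition 3.2, a tame lift $k$ of $p$ has continuous trace function.

Put $k_i=k\oplus P_i$, viewed in $M$, and
$$E_i=(B+\mathbb Ck_i)\otimes\mathcal Z .$$
These are extensions as in (1), with $A=\mathcal Z$. They have the same injective exponential map. So their six-term sequences agree, with $K_0(E_i)=K_0(B)$.

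For both algebras, $X$ consists of the measures $\mu$ on $\mathbb N$ with $\sum n^2\mu_n<\infty$. By (7), $\tilde T(E_i)=X\times[0,\infty)$ as cones. The sets $\{\hat k_i\le c\}$ are compact, and $L(B)$ together with $\hat k_i$ separates points. So these functions generate the topology of $\tilde T(E_i)$.

The series $\hat k_2-\hat k_1=\sum n\mu_n$ has partial sums in $L(B)$, and it converges uniformly on each set $\{\hat k_i\le c\}$. It is therefore continuous for both topologies, so the topologies coincide. The pairings $\rho$ agree because $K_0(E_i)=K_0(B)$. Thus the invariants without $\vartheta$ are isomorphic.

A stable isomorphism would act as the identity on the ordered groups $K_0(B)=K_0(A)=\mathbb Z$. It would therefore preserve $T$ and induce a permutation $\varsigma$ of $\mathbb N$. Preservation of $\vartheta[1]$ would make $f_2(n)-f_1(\varsigma(n))$ bounded. This is impossible, since $|n^2+n-m^2|\ge n$ for every integer $m$. ∎
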